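\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\BC{\mathbb{C}}
\def\BP{\mathbb{P}}
\def\BQ{\mathbb{Q}}
\def\CF{\mathcal{F}}
\def\CO{\mathcal{O}}
\def\CU{\mathcal{U}}
\def\CV{\mathcal{V}}
\def\oM{\overline{\mathcal{M}}}
\def\sT{\mathsf{T}}
\def\sE{\mathsf{e}}
\def\sF{\mathsf{f}}
\def\sH{\mathsf{h}}
\def\bd{\mathbf{d}}
\def\bp{\mathbf{p}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\ep{\epsilon}
\def\re{\mathrm{e}}
\def\pb{\mathrm{par}}
\def\Bun{\mathrm{Bun}}
\def\Gr{\mathrm{Gr}}
\def\eu{\sqrt{\mathrm{eu}}}
\def\fsl{\mathfrak{sl}}
\def\slhat{\widehat{\mathfrak{sl}}_2}

\title{Instanton spaces and conformal blocks in arbitrary genus}
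\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Alday--Gaiotto--Tachikawa relation between $SU(2)$ instanton partition functions and Virasoro conformal blocks for every genus, every number of punctures and every pants decomposition. Earlier proofs treat linear and cyclic quivers. We also prove the version with a surface defect, which relates affine Laumon spaces of rank two to conformal blocks of $\slhat$. The partition functions are defined on a resolution of the Uhlenbeck space by stable maps, over which the orthogonal bundle of trifundamental zero modes extends.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Instanton space}
Let $\Bun_d$ be the moduli space of $SL_2$-bundles on $\BP^1\times\BP^1$ with $c_2=d$, trivialized along the two lines at infinity. It is smooth of dimension $4d$. A torus acts on it, with weights $\ep_1,\ep_2$ on the base and $\pm a$ on the trivialization. Summed over $d$, the localized equivariant intersection cohomology of the Uhlenbeck compactification of $\Bun_d$ is a Verma module of the Virasoro algebra \cite{MO,SV,BFN}.

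This is the part of the conjecture of Alday, Gaiotto and Tachikawa \cite{AGT} that describes a cylinder. The full conjecture concerns a punctured surface cut into pairs of pants, with dual trivalent graph $\Gamma$. On one side is the Virasoro conformal block $\CF_\Gamma$. On the other is a gauge theory with one $SL_2$ for each internal edge and one half-hypermultiplet $\BC^2\otimes\BC^2\otimes\BC^2$ for each vertex. Its instanton partition function should be the equivariant integral of an Euler class over $\prod_e\Bun_{d_e}$. The prediction is that the two agree, up to a factor independent of the parameters $a$ on the internal edges.

If every vertex has an external leg, then $\Gamma$ is a linear or cyclic quiver. The matter representation is then polarized, and Nekrasov's formula \cite{Nek} defines the integral using torsion-free sheaves. The conjecture has been proved in this setting, see \cite{FL,AFLT,Ne2}. This leaves out all surfaces of genus at least two, and most pants decompositions in genus zero and one. At a vertex with three internal legs the zero modes form an orthogonal bundle with no preferred isotropic half, and its self-duality is lost on torsion-free sheaves. Hollands, Keller and Song \cite{HKS} proposed contour integrals for such theories and tested them in low degrees. They also explained that different regularizations should be related by a change of coupling constants. To our knowledge, no proof was available for any graph with such a vertex.

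We keep the bundles locally free and let the surface degenerate. This gives a smooth stack $\oM_\bd$, proper and birational over the Uhlenbeck space. The orthogonal bundles $\CV_v$ of zero modes extend to it using spin structures, and we set
\[
Z_\Gamma=\sum_\bd Q^\bd\int_{\oM_\bd}\prod_v\eu(\CV_v).
\]
Theorem \ref{main} states that, for every $\Gamma$,
\[
\CF_\Gamma=\exp\bigl(f_0+f_1\,\ep_2/\ep_1\bigr)\,Z_\Gamma,\qquad f_0,f_1\in\BQ[[Q]].
\]
No change of variables is needed: the instanton counting parameters $Q_e$ are the plumbing parameters for horocyclic coordinates \cite{Kra}. Corollary \ref{scheme} shows that any other regularization with the same residues and pole structure differs from ours only by a change of couplings and an elementary factor. We do not analyze the integrals of \cite{HKS} themselves.

\subsection{Affine Laumon space}
Adding a parabolic structure along a line leads to affine Laumon spaces, and replaces the Virasoro algebra by an affine Lie algebra \cite{Bra}. In K-theory one obtains the universal Verma module of $U_q(\widehat{\mathfrak{gl}}_n)$ \cite{Ne3}. Shen \cite{Shen} showed that the integral K-theory specializes to the dual Verma module at every non-critical weight.

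These results again describe a cylinder. For $n=2$, Alday and Tachikawa \cite{AT} predicted that integrals over affine Laumon spaces compute conformal blocks of $\slhat$. The expected differential equations were established for the one-punctured torus in \cite{Ne1} and for the four-punctured sphere in \cite{NT}. Theorem \ref{main_par} proves such a relation, in equivariant cohomology, for every $\Gamma$. Here a change of the surface defect couplings is needed. It is read off from the expansion of the block at the critical level, the level that has to be excluded in \cite{Shen}.

\subsection{Strategy of proof}
We regard both sides as functions of $\ep_1$ and use a rigidity argument. A series is determined by its residues at nonzero poles, the form of its singularity at $\ep_1=0$, and its expansion at $\ep_1=\infty$ (Lemma \ref{rigid}). Comparing residues with Zamolodchikov's recursion \cite{Z84} is the method of \cite{FL}. For recursions in higher genus see \cite{CCY}.

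On the geometric side we follow Braverman \cite{Bra} in viewing the partition function as a $J$-function of an affine flag variety. Localization on stable maps \cite{Kon,Giv,Bro} then supplies all three pieces of data. The new inputs are the spin extension of the matter bundle and an orientation compatible with degeneration. This is done in Section \ref{geom}, for both theorems at once.

On the algebraic side, $\ep_1=0$ and $\ep_1=\infty$ are both classical limits of the Virasoro block. At $\ep_1=\infty$ all monodromies are parabolic, and horocyclic coordinates make the leading term vanish (Section \ref{vir}). For $\slhat$, the point $\ep_1=\infty$ is the critical level, and we reduce to the Virasoro case by the Sugawara construction (Section \ref{aff}).

\section{Instanton spaces and their partition functions}\label{geom}
Fix a connected trivalent graph $\Gamma$ with a cyclic order of the three legs at each vertex. Loops, multiple edges and external edges are allowed. To each edge $e$ attach a symplectic plane $W_e=W_e^+\oplus W_e^-$. Let $\sT$ be the torus with characters $\ep_1/2$, $\ep_2/2$ and $a_e$. It acts on $W_e^\pm$ with weight $\pm a_e$. It acts on two lines $\BP^1$ and $X=\BP^1$ with tangent weights $\ep_1$ and $\ep_2$ at $0$. The coordinate on $X$ is $y$.

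All series in $Q$ are formal. Statements about poles and asymptotics refer to each coefficient separately.

\subsection{Moduli spaces}
\subsubsection{Definition}
Let $\bd=(d_e)$ be indexed by the internal edges. The stack $\oM_\bd$ classifies:
\begin{itemize}
\item a nodal curve $C$ of arithmetic genus zero, with a degree one map to $\BP^1$ that is an isomorphism over a neighborhood of $\infty$;
\item for each internal edge, an $SL_2$-bundle $E_e$ on $C\times X$ with $c_2=d_e$, identified with $W_e\otimes\CO$ along $D=(C\times\infty)\cup(\infty\times X)$.
\end{itemize}
A component of $C$ that is contracted in $\BP^1$, and over which all $c_2(E_e)$ vanish, must have at least three nodes. For external edges we put $E_e=W_e\otimes\CO$. The open locus $C=\BP^1$ is $\Bun_\bd=\prod_e\Bun_{d_e}$. We call this the \emph{plain case}.

Let $\sigma\in\sT$ be the element on which the characters $\ep_1/2,\ep_2/2,a_e$ take the values $1,\sqrt{-1},\sqrt{-1}$. Let it act on $C\times X$ by $y\mapsto-y$. In the \emph{parabolic case} we use the closed substack $\oM^\pb_\bd$ where the action of $\sigma$ on the trivializations extends to the $E_e$. Such bundles are the same as parabolic bundles on $C\times(X/\sigma)$. The locus $C=\BP^1$ is the locally free locus in a union of products of affine Laumon spaces for $n=2$, see \cite{FR}.

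\begin{lemma}\label{vanish}
Let $C$ be a nodal curve of arithmetic genus zero, and let $F$ be a vector bundle on $C\times X$ that is trivial on $C\times\infty$. Let $\mathcal G$ be a coherent sheaf on $C$ with $H^1(\mathcal G)=0$. Then $H^2(F\otimes\mathcal G)=0$. If also $H^0(\mathcal G)=0$, then $H^0(F\otimes\mathcal G)=0$.
\end{lemma}
\begin{proof}
Since $H^1(\CO_C)=0$, the bundle $F$ is trivial on $C\times y$ for all but finitely many $y$. So the first direct image of $F\otimes\mathcal G$ on $X$ is torsion. Under the second assumption the zeroth direct image is torsion-free of rank zero.
\end{proof}

\subsubsection{Stable maps}
Let $\Gr$ be the thick affine Grassmannian. It classifies $SL_2$-bundles on $X$ trivialized on the formal neighborhood of $\infty$, and its base point is the trivial bundle $p_0$. We use the following facts from \cite{BFG,Kat}. The scheme $\Gr$ is closed in an infinite-dimensional projective space, and $\CO(1)$ computes $c_2$. The space $\Bun_\bd$ is the space of based maps $\BP^1\to\prod_e\Gr$. Its closure in the space of based quasimaps is an affine variety, the Uhlenbeck space $\CU_\bd$.

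Since $\CO_C(-\infty)$ is acyclic, a trivialization along $D$ extends uniquely to the formal neighborhood of $C\times\infty$. So $\oM_\bd$ is the stack of based stable maps to $\BP^1\times\prod_e\Gr$ of degree $(1,\bd)$. In the parabolic case $\Gr$ is replaced by the fixed locus $\Gr^\sigma$.

\begin{proposition}
The stacks $\oM_\bd$ and $\oM^\pb_\bd$ are smooth and Deligne--Mumford, and the nodal locus is a normal crossing divisor. There is a proper birational morphism $\oM_\bd\to\CU_\bd$.
\end{proposition}
\begin{proof}
Lemma \ref{vanish} gives $H^2(\mathrm{ad}\,E_e(-D))=0$, so both stacks are smooth over the stack of curves. They are separated and Deligne--Mumford by the usual argument for stable maps. The images of the contracted components have codimension two in $\oM_\bd\times\BP^1$. Hence the universal map extends across them to a quasimap, which defines $\oM_\bd\to\CU_\bd$.

The coordinates of the universal quasimap are polynomials of bounded degree over the noetherian ring $\BC[\CU_\bd]$. They are therefore linear combinations of finitely many of them. These finitely many define maps from $\BP^1$ to a product $\mathbf P$ of finite-dimensional projective spaces. Let $\mathcal K$ be the closure of $\Bun_\bd$ in $\CU_\bd\times\overline M_{0,0}(\BP^1\times\mathbf P)$. It is proper over $\CU_\bd$. Its curves have no contracted component over $\infty$, since the quasimaps have no base point there.

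The same linear combinations extend the universal stable map over $\mathcal K$ to the infinite-dimensional projective spaces. By density it lands in $\prod_e\Gr$. We obtain a proper morphism $\mathcal K\to\oM_\bd$ over $\CU_\bd$. Its image is dense, so it is surjective, and $\oM_\bd$ is proper over $\CU_\bd$.
\end{proof}

In particular, $\int_{\oM_\bd}1=\int_{\CU_\bd}1$ is the usual partition function of the pure gauge theory.

\subsection{The matter bundle}
\subsubsection{Spin curves}
Give each node of $C$ a $\mu_2$ orbifold structure. The dualizing sheaf then has a square root, unique up to isomorphism, and such spin curves form a smooth stack \cite{AJ}. The direct image $\theta$ of the square root on $C$ is $\bigoplus_j\CO_{C_j}(-1)$, the sum of the theta characteristics of the components $C_j$. Passing to spin curves changes neither the coarse space of $\oM_\bd$ nor its rational equivariant cohomology. Put $K^{1/2}=\theta\boxtimes K_X^{1/2}$.

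For a vertex $v$, let $E_1,E_2,E_3$ be the bundles on its legs in cyclic order, and set
\[
\CV_v=H^1(C\times X,\;E_1\otimes E_2\otimes E_3\otimes K^{1/2}).
\]
By Lemma \ref{vanish} this is a vector bundle of rank $4(d_1+d_2+d_3)$. Serre duality and the three symplectic forms give it an invariant nondegenerate symmetric form. Each fiber is an orthogonal sum $\bigoplus_j\CV_v(C_j)$.

In the parabolic case, $\CV_v$ denotes the $\sigma$-invariant part of this bundle. There we refine the degree to $d_e=d_{e,0}+d_{e,1}$, where $d_{e,0}$ and $d_{e,1}$ are the multiplicities of the eigenvalues $-1$ and $+1$ of $\sigma$ on $H^1(E_e\otimes K^{1/2})$.

\subsubsection{Orientation}
An orientation of an orthogonal bundle of even rank is a choice of one of the two families of maximal isotropic subspaces, called positive. An oriented bundle has a square root Euler class $\eu$ \cite{EG}. This class is multiplicative, and it equals the Euler class of any positive maximal isotropic subbundle.

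\begin{lemma}\label{orient}
The bundle $\CV_v$ has an orientation with the following properties, for each cyclic labeling of the legs.
\begin{itemize}
\item[(a)] It is the sum of orientations of the $\CV_v(C_j)$, each depending only on the bundles on $C_j\times X$.
\item[(b)] Suppose that on $C_j\times X$ the bundle $E_3$ is pulled back from $X$, and let $L\subset E_3$ be a line subbundle on $X$. Then the maximal isotropic subspace $H^1(E_1\otimes E_2\otimes L\otimes K^{1/2})$ has sign $(-1)^{n}$, where $n$ is the degree of $E_2$ on $C_j$.
\end{itemize}
In the parabolic case of (b), we assume that $L$ is $\sigma$-stable with eigenvalue $\sqrt{-1}$ at $y=0$. We take invariants, and $n$ is the part $d_{e,1}$ of the degree of $E_2$ on $C_j$.
\end{lemma}
\begin{proof}
We work on the stack $\mathfrak B$ of genus zero spin curves $C$ with three $SL_2$-bundles on $C\times X$ trivialized along $C\times\infty$. In the parabolic case all bundles are $\sigma$-equivariant. Let $\mathfrak Y$ be the stack of such triples on $X$. By Lemma \ref{vanish}, $\mathfrak B$ is smooth over the stack of spin curves. By the same lemma, for fixed $C$ and $x\in C$, restriction to $x\times X$ is a smooth map to $\mathfrak Y$.

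Outside codimension two, a triple in $\mathfrak Y$ is either trivial or has exactly one nontrivial member, isomorphic to $\CO(1)\oplus\CO(-1)$. The latter triples form a smooth divisor. Let $\mathfrak B^\circ$ be the open substack where $C\to\mathfrak Y$ avoids the codimension two locus and meets this divisor transversally at smooth points of $C$. By generic smoothness, $\mathfrak B^\circ$ is dense in every fiber of $\mathfrak B$ over the stack of curves.

On $\mathfrak B^\circ$, projection to $C$ gives an orthogonal decomposition
\[
H^1(E_1\otimes E_2\otimes E_3\otimes K^{1/2})=\bigoplus_x\ell_x\otimes W_{i+1}\otimes W_{i-1}.
\]
Here $x$ runs over the intersection points, $E_i$ is the bundle that jumps at $x$, and $\ell_x$ is an orthogonal line. The subspace $\bigoplus_x\ell_x\otimes W_{i+1}\otimes W_{i-1}^+$ is maximal isotropic and $\sigma$-stable. We declare it, or its invariant part, to be positive. Orientations form an \'etale double cover of the smooth stack $\mathfrak B$, so this section extends uniquely. Property (a) holds on $\mathfrak B^\circ$, and hence everywhere by fiberwise density.

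For (b), let $\mathcal T$ be the first direct image of $E_1\otimes E_2\otimes\theta$ on $X$. It is a torsion sheaf, and the subspace in question is $H^0(\mathcal T\otimes L\otimes K_X^{1/2})$. Only a finite jet of $L$ along $\operatorname{supp}\mathcal T\cup\{0\}$ matters. The allowed jets form a connected space and can be chosen locally in families. So the sign is locally constant, and we may compute it on $\mathfrak B^\circ$ with $L=W_3^+$.

Where $E_1$ jumps, the subspace is positive. Where $E_2$ jumps, we compare $\ell_x\otimes W_1\otimes W_3^+$ with $\ell_x\otimes W_1^+\otimes W_3$. These planes meet in a line, so they lie in opposite families. Their invariant parts coincide if $\sigma=-1$ on $\ell_x$. They are the two different isotropic lines if $\sigma=1$ on $\ell_x$.
\end{proof}

\begin{definition}
The partition function of $\Gamma$ is
\[
Z_\Gamma=\sum_\bd Q^\bd\int_{\oM_\bd}\prod_v\eu(\CV_v),\qquad Q^\bd=\prod_eQ_e^{d_e}.
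\]
The integral is defined by $\sT$-localization. The series $Z^\pb_\Gamma$ is defined in the same way from $\oM^\pb_\bd$, with $Q^\bd=\prod_eQ_{e,0}^{d_{e,0}}Q_{e,1}^{d_{e,1}}$.
\end{definition}

\subsection{Recursive series}
A \emph{label} $\nu=(e,\pm,r,s)$ consists of an internal edge, a sign, and integers $r,s\geq1$. In the parabolic case $s$ must be odd. Put
\[
H_\nu=r\ep_1+s\ep_2\mp2a_e,\qquad a_e'=\pm s\ep_2-a_e .
\]
Let $a^\nu$ be the tuple $a$ with $a_e$ replaced by $a'_e$. Consider the set of weights
\[
V=\bigl\{\tfrac12(k\ep_1+l\ep_2):\ k=1-r,3-r,\dots,r-1,\ \ l=1-s,3-s,\dots,s-1\bigr\}.
\]
In the plain case let $V_0=V_1=V$ and $Q^\nu=Q_e^{rs}$. In the parabolic case split $V=V_0\sqcup V_1$, where the weights with $l\equiv s-1\pmod 4$ form $V_1$ for the sign $+$ and $V_0$ for the sign $-$. In that case let $Q^\nu=Q_{e,0}^{|V_0|}Q_{e,1}^{|V_1|}$. Each $V_i$ is stable under $w\mapsto-w$. Define
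\[
P_\nu(b,b')=\prod_{w\in V_1}(b'-b+w)\prod_{w\in V_0}(b'+b+w),\qquad
D_\nu=\prod_{\substack{-r<k\leq r,\ -s<l\leq s\\(k,l)\neq(0,0)}}(k\ep_1+l\ep_2).
\]
In the parabolic case $D_\nu$ includes only even $l$.

Suppose that $e$ is not a loop. At each end of $e$, label the legs cyclically so that $e$ is leg $1$, and form $P_\nu(a_2,a_3)$. Let $R_\nu$ be the product of these two factors divided by $D_\nu$. If $e$ is a loop and $b$ is the parameter of the remaining leg, let $R_\nu=P_\nu(a_e,b)P_\nu(b,a_e')/D_\nu$.

\begin{definition}
A series $F$ in $Q$, with constant term $1$ and coefficients in $\BQ(\ep_1,\ep_2,a)$, is \emph{recursive} if it has two properties as a function of $\ep_1$.
\begin{itemize}
\item[(P1)] Apart from $0$ and $\infty$, it has at most simple poles at the $H_\nu=0$, and
\[
H_\nu F=Q^\nu R_\nu\,F(a^\nu)\qquad\text{on }H_\nu=0 .
\]
\item[(P2)] The series $\ep_1\log F$ is regular at $\ep_1=0$.
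\end{itemize}
\end{definition}
The right side in (P1) is well defined. Indeed, $2a'_e=\pm(s\ep_2-r\ep_1)$ on $H_\nu=0$, and this is not the position of a pole.

\begin{lemma}\label{rigid}
If $F$ and $G$ are recursive and $F-G=O(\ep_1^{-2})$ as $\ep_1\to\infty$, then $F=G$.
\end{lemma}
\begin{proof}
Consider a coefficient of $F-G$ of least total degree. By (P1) it has no nonzero pole. It is also a coefficient of $\log F-\log G$, so by (P2) it has at most a simple pole at $0$. Being $O(\ep_1^{-2})$, it vanishes.
\end{proof}

\subsection{Localization}
\subsubsection{Invariant curves}
The fixed points of $\Gr$ are $p_n=\CO(-n)\oplus\CO(n)$, $n\in\mathbb Z$. The fiber of $p_n$ at $y=0$ has weights $\pm(a-n\ep_2)$. A neighborhood of $p_0$ is equivariantly isomorphic to $y^{-1}\fsl_2[[y^{-1}]]$, whose weights are $s\ep_2\mp2a$ and $s\ep_2$ for $s\geq1$. The weight $s\ep_2\mp2a$ is tangent to an invariant $\BP^1$ joining $p_0$ to $p_{\pm s}$. This curve is the orbit of a root subgroup $SL_2\subset SL_2((y^{-1}))$. It lies in $\Gr^\sigma$ exactly when $s$ is odd.

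There are no other complete invariant curves through the base point of $\prod_e\Gr$. Any other such curve would be fixed pointwise by the framing torus. Its bundles would split into line bundles of degree zero along the curve, so they would have $c_2=0$.

Monomial matrices in $SL_2((y^{-1}))$ permute the $p_n$ transitively, and so do the $\sigma$-invariant ones. Hence the same description holds at any fixed point $p$, with $a$ replaced by $a(p)$. Here $a(p)$ is the weight of the $\sqrt{-1}$-eigenline of $\sigma$ in the fiber at $y=0$. In the plain case either weight can be used, because our formulas are even in each $a_e$. Moving along the curve above replaces $a_e$ by $a_e'$.

Let $C_\nu$ be the $r$-fold cover of that curve in the $e$-th factor, ramified at a point $o$ over $p_0$ and at a point $o'$ over the other end. The tangent weight at $o'$ is
\[
\omega_\nu=(\pm2a_e-s\ep_2)/r,\qquad\text{so that}\quad H_\nu=r(\ep_1-\omega_\nu).
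\]

\begin{lemma}\label{edge}
The degree of $C_\nu$ is recorded by $Q^\nu$. The space of deformations of the map fixing the image of $o$ has exactly one zero weight. The product of its other weights is $D_\nu$, and $\prod_v\eu(\CV_v(C_\nu))=R_\nu D_\nu$. Both are evaluated at $\ep_1=\omega_\nu$. The same holds at any fixed point $p$, with $a$ replaced by $a(p)$.
\end{lemma}
\begin{proof}
Write $t_1=\re^{\omega_\nu}$ and $t_2=\re^{\ep_2}$. For an equivariant bundle $F$ that is trivial along $C_\nu\times\infty$, the Lefschetz formula gives
\begin{equation}\label{lef}
\operatorname{ch}H^1(F\otimes K^{1/2})=\frac{F_{(o,0)}-F_{(o',0)}}{(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2})},
\end{equation}
since the two points at $y=\infty$ cancel. We compute on the group defined by $\re^{\pm2a_e}=t_1^rt_2^s$. In the parabolic case this group contains $\sigma$, with $t_1^{1/2}=1$.

The two fibers of $E_e$ are $W=\re^{a_e}+\re^{-a_e}$ and $W'=\re^{a'_e}+\re^{-a'_e}$. They satisfy
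\[
W-W'=\re^{\pm a_e}(1-t_1^{-r})(1-t_2^{-s}).
\]
Thus $H^1(E_e\otimes K^{1/2})$ has weights $V$. In the parabolic case $\sigma$ acts by $+1$ on $V_1$ and by $-1$ on $V_0$. This gives the degree.

The deformation space is $H^1(\mathrm{ad}\,E_e\otimes K^{1/2})\,(t_1t_2)^{1/2}$. Its character is
\[
\frac{W^2-W'^2}{(1-t_1^{-1})(1-t_2^{-1})}=\sum_{-r<k\leq r}\ \sum_{-s<l\leq s}t_1^kt_2^l .
\]
The $\sigma$-invariant terms are those with $l$ even. This gives $D_\nu$.

Now let $e$ be leg $1$ at $v$. If $e$ is not a loop, Lemma \ref{orient}(b) gives a positive subspace with character $V\,W_2\,\re^{a_3}$, or its invariant part. Its Euler class is $P_\nu(a_2,a_3)$. If $e$ is a loop formed by legs $1$ and $2$, the same lemma gives a subspace with character $V(W+W')\re^{b}$, or its invariant part, and sign $(-1)^{|V_1|}$. We obtain
\[
(-1)^{|V_1|}P_\nu(a_e,b)P_\nu(a'_e,b)=P_\nu(a_e,b)P_\nu(b,a'_e).
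\]
Finally, \eqref{lef} involves only fibers at $y=0$, so the computation is the same at every fixed point.
\end{proof}

\subsubsection{Summing over trees}
\begin{proposition}\label{geomrec}
The series $Z_\Gamma$ and $Z^\pb_\Gamma$ are recursive, and they equal $1+O(\ep_1^{-2})$.
\end{proposition}
\begin{proof}
Write $Z$ for either series. At a fixed point with $\bd\neq0$, the map is constant on the component parametrized by $\BP^1$. A fixed stable map $(C',o)$ with $o\mapsto p_0$ is attached to it at $0$. As in \cite{Kon}, $C'$ is a tree of covers $C_\nu$ and of components on which the map is constant. So the fixed locus is proper.

Moving and smoothing the node $o$ have weights $\ep_1$ and $\ep_1-\psi$, where $\psi$ is the equivariant cotangent class of $C'$ at $o$. Nothing else depends on $\ep_1$. Hence
\[
\ep_1Z=\ep_1+Y(\ep_1),\qquad Y(\hbar)=\sum_{\bd\neq0}Q^\bd\int\frac{\prod_v\eu(\CV_v)}{\hbar-\psi},
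\]
where we integrate over the stable maps $(C',o)$. In particular $Z=1+O(\ep_1^{-2})$.

The sheaf $\CO_{C'}(-o)$ is filtered by the sheaves $\CO_{C_j}(-o_j)$, where $o_j$ is the point of $C_j$ nearest to $o$. So the deformations of the map split, in K-theory, into contributions of the components. The integrand splits in the same way by Lemma \ref{orient}(a). Constant components contribute to neither. Write $Y=Y_1+Y_2$, according to whether $o$ lies on a cover or on a constant component.

Suppose that $o\in C_\nu$. Then $\psi=\omega_\nu$, and the cover has $r$ automorphisms. The zero weight in Lemma \ref{edge} cancels against the scaling of $C_\nu$. If $o'$ is a smooth point, there is a further infinitesimal automorphism, of weight $\omega_\nu$. If $o'$ is a node, its smoothing has weight $\omega_\nu-\psi'$, where $\psi'$ is the cotangent class of the rest of the curve. Summing over the rest of the curve then gives $Y(\omega_\nu)$ with $a$ replaced by $a^\nu$. Therefore
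\[
Y_1(\hbar)=\sum_\nu\frac{Q^\nu}{r(\hbar-\omega_\nu)}\,\bigl(\ep_1R_\nu Z(a^\nu)\bigr)\big|_{\ep_1=\omega_\nu}.
\]

Otherwise, $o$ lies on a maximal connected constant subcurve, with $k\geq2$ branches of the first kind attached. This gives
\[
Y_2(\hbar)=\sum_{k\geq2}\frac1{k!}\int_{\overline M_{0,k+1}}\frac{Y_1(-\psi_1)\cdots Y_1(-\psi_k)}{\hbar-\psi_0}.
\]
Its coefficients are polynomials in $\hbar^{-1}$, so (P1) follows.

For (P2), expand $Y_1(-\hbar)=\sum_n\tau_n\hbar^n$ and put $\phi(x)=\sum_n\tau_nx^n/n!$. Let $u$ be the series in $Q$ solving $u=\phi(u)$. Integrals of $\psi$-classes over $\overline M_{0,k+1}$ are multinomial coefficients, so
\[
\hbar Y_2=\sum_{k\geq2}\frac1{k!}\,\partial_x^{k-2}\bigl(\phi^k\re^{x/\hbar}\bigr)\big|_{x=0}=\int_0^u(\phi(x)-x)\,\re^{x/\hbar}\,dx .
\]
To check the second equality, replace $\phi$ by $t\phi$ and differentiate in $t$; the result is the Lagrange inversion formula. Integrate by parts repeatedly. The boundary term at $x=0$ contributes $-\hbar-Y_1(\hbar)$ to $Y_2$, and we are left with
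\[
Z=\re^{u/\ep_1}\bigl(1-\phi'(u)+\ep_1\phi''(u)-\ep_1^2\phi'''(u)+\cdots\bigr).
\]
This proves (P2).
\end{proof}

\section{\texorpdfstring{$Z_\Gamma$}{Z} and Virasoro conformal blocks}\label{vir}
Let $M(a)$ be the Virasoro Verma module with
\[
c=1+\frac{6(\ep_1+\ep_2)^2}{\ep_1\ep_2},\qquad\Delta(a)=\frac{(\ep_1+\ep_2)^2/4-a^2}{\ep_1\ep_2}.
\]
It has a highest weight vector $v$, and a Shapovalov form with $\langle v,v\rangle=1$ for which $L_n$ is adjoint to $L_{-n}$.

A pair of pants is the $z$-sphere with marked points $0,1,\infty$. Uniformize it by the modular function $z=\lambda(\tau)$. The \emph{horocyclic coordinate} at $0$ is $\xi=16\,\re^{\pi\sqrt{-1}\tau}$, so that $z=\xi-\xi^2/2+\cdots$. Transport it to $1$ and $\infty$ by the map $\gamma(z)=1/(1-z)$ of order three. Let
\[
\rho:M(a_1)\otimes M(a_2)\otimes M(a_3)\to\BQ(\ep_1,\ep_2,a)
\]
be the three-point block in these coordinates. It is the unique functional with $\rho(v_1,v_2,v_3)=1$ that is invariant under the vector fields with poles only at the marked points, lifted to the central extension using the projective structure of the sphere \cite{FB}. It is cyclically symmetric. Its values on PBW monomials are polynomial in $c$ and the $\Delta_i$.

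To define the \emph{conformal block} $\CF_\Gamma$, place $\rho$ at each vertex and $v$ on each external edge. On each internal edge, contract with the inverse Shapovalov form of $M(a_e)$, weighted by $Q_e^d$ in degree $d$. This is the block on the surface plumbed by $\xi\xi'=Q_e$, divided by $\prod_eQ_e^{\Delta(a_e)}$.

\begin{theorem}\label{main}
For every $\Gamma$ there are series $f_0,f_1\in\BQ[[Q]]$ without constant term such that
\[
\CF_\Gamma=\exp\bigl(f_0+f_1\,\ep_2/\ep_1\bigr)\,Z_\Gamma .
\]
\end{theorem}

\begin{example}
Take the one-punctured torus, with internal weight $\Delta=\Delta(a)$ and external weight $\Delta'=\Delta(b)$. The stack $\oM_1$ has two fixed points. The coefficient of $Q$ in $Z_\Gamma$ is
\[
-\sum_\pm\frac{(b^2-a^2)(b^2-(a\mp\ep_2)^2)}{\pm2a\,\ep_1\ep_2(\ep_1+\ep_2\mp2a)}=-\frac{(\Delta-\Delta')(\Delta-\Delta'+1)}{2\Delta}.
\]
The coefficient of $Q$ in $\CF_\Gamma$ is $-\bigl((\Delta-\Delta')^2+2\Delta-\Delta'\bigr)/2\Delta$. The difference is the constant $-1/2$.
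\end{example}

\subsection{Poles}
We use three known facts.

First, up to a constant, the Kac determinant in degree $d$ is
\[
\prod_{r,s\geq1}\Bigl(\Delta(a)-\Delta\bigl(\tfrac12(r\ep_1+s\ep_2)\bigr)\Bigr)^{p(d-rs)},
\]
where $p$ is the partition function. On $H_\nu=0$ there is a singular vector $\chi_\nu=(L_{-1}^{rs}+\cdots)v$, which generates a copy of $M(a')$.

Second, the formula of Feigin and Fuchs \cite{FF} gives
\begin{equation}\label{fusion}
\rho(\chi_\nu,v_2,v_3)=\varkappa^{-rs}P_\nu(a_2,a_3),\qquad\varkappa=\ep_1\ep_2 .
\end{equation}
This is unchanged by replacing $z$ with $\xi$, since $\chi_\nu$ is singular and $d\xi/dz=1$ at $0$.

Third, extend $\chi_\nu$ in any regular way off $H_\nu=0$. The formula conjectured in \cite{Z04} and proved by Yanagida \cite{Yan} reads, in our variables,
\begin{equation}\label{norm}
\langle\chi_\nu,\chi_\nu\rangle=\varkappa^{-2rs}D_\nu H_\nu+O(H_\nu^2).
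\end{equation}

\begin{lemma}\label{poles}
The block $\CF_\Gamma$ satisfies (P1).
\end{lemma}
\begin{proof}
The Kac determinant locates the poles. At a generic point of $H_\nu=0$, its order of vanishing equals the dimension of the corresponding graded piece of $M(a_e')\subset M(a_e)$. So $M(a'_e)$ is the radical of the form, and the first derivative of the form is nondegenerate on it. This derivative is contravariant. By \eqref{norm} it is $\varkappa^{-2rs}D_\nu$ times the Shapovalov form of $M(a'_e)$. The inverse form therefore has a simple pole, whose residue is the inverse of this derivative.

By uniqueness and \eqref{fusion}, restricting $\rho$ to $M(a'_e)$ in one leg gives $\varkappa^{-rs}P_\nu$ times the normalized three-point block. Do this at the two ends of $e$, one after the other. For a loop, the second step sees the weight $a'_e$ in the first leg. The powers of $\varkappa$ cancel, and the resulting factor is $Q^\nu R_\nu$.
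\end{proof}

\subsection{Classical limit}
The next lemma is a form of the exponentiation of conformal blocks, cf.\ \cite{BDK}. Its proof applies without change to the blocks of $\slhat$ defined in Section \ref{aff}.

Write the highest weights, including the central charge, as $\Lambda_e/\kappa$ for a new variable $\kappa$. Let $X_i$ be a basis of root vectors of the negative subalgebra. On each internal edge put $N_i=\kappa\langle X_iv,X_iv\rangle$, a linear function of $\Lambda_e$. Let $A$ be the ring of rational functions of $\kappa$ and the $\Lambda_e$ whose denominator, at $\kappa=0$, is a product of such $N_i$.

\begin{lemma}\label{exp}
The coefficients of $\kappa\log\CF_\Gamma$ lie in $A$. At $\kappa=0$ they lie in the square of the ideal generated by the one-point values $\kappa\rho(X_iv_1,v_2,v_3)$, taken over all vertices and cyclic labelings.
\end{lemma}
\begin{proof}
Put $|\bx\rangle=\exp(\sum x_iX_i)v$. The map from a Verma module to a tensor product of two Verma modules sends $|\bx\rangle$ to $|\bx\rangle\otimes|\bx\rangle$. By uniqueness of $\rho$ and of the form, their values on these vectors are multiplicative in the highest weights. They are also polynomial in the weights, so their logarithms are linear. Thus
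\[
\langle\by|\bx\rangle=\re^{G(\bx,\by)/\kappa},\qquad
\rho\bigl(|\bx^1\rangle,|\bx^2\rangle,|\bx^3\rangle\bigr)=\re^{S(\bx^1,\bx^2,\bx^3)/\kappa},
\]
with $G$ and $S$ linear in the $\Lambda_e$. Every monomial of $G$ has the same positive degree in $\bx$ and in $\by$, for the grading by roots. The quadratic part of $G$ is $\sum N_ix_iy_i$.

Identify a polynomial $u(\bp)$ with the vector $u(\kappa\partial_\bx)|\bx\rangle|_{\bx=0}$. The Shapovalov form becomes the operator
\begin{equation}\label{Sigma}
(\Sigma u)(\by)=u(\kappa\partial_\bx)\,\re^{G(\bx,\by)/\kappa}\big|_{\bx=0}.
\end{equation}
Its matrix entries are polynomial in $\kappa$. Modulo $\kappa$, it is the substitution sending $p_i$ to $N_iy_i$ plus a polynomial in variables of smaller degree. So $\Sigma$ is invertible over $A$ in each degree.

Recall the linked cluster expansion. For series $B(\bp)$ and $B'(\bx)$, the expression
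\[
\kappa\log\Bigl(\re^{B(\kappa\partial_\bx)/\kappa}\,\re^{B'(\bx)/\kappa}\big|_{\bx=0}\Bigr)
\]
is a sum over connected bipartite graphs. The vertices are weighted by Taylor coefficients of $B$ and $B'$, and a graph with first Betti number $g$ carries the factor $\kappa^g$. In our applications the grading leaves finitely many graphs in each degree.

Write the inverse form as $\re^{B(\bp,\bp')/\kappa}$. It is characterized by $\Sigma\,\re^{B/\kappa}=\re^{\by\cdot\bp'/\kappa}$. Suppose that the part $B_{<d}$ of degree less than $d$ is defined over $A$. By the expansion, $\Sigma\,\re^{B_{<d}/\kappa}=\re^{U/\kappa}$ with $U$ defined over $A$. Comparing terms of degree $d$ gives $\Sigma B_d=(\by\cdot\bp'-U)_d$. By induction, $B$ is defined over $A$.

Now $\CF_\Gamma$ is obtained by contracting the series $\re^{B/\kappa}$ on the edges with the series $\re^{S/\kappa}$ at the vertices. The expansion proves the first assertion. At $\kappa=0$ only trees contribute, and each has at least two leaves. Every monomial of $B$ involves both $\bp$ and $\bp'$, so the leaves are linear terms of $S$. These are the one-point values.
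\end{proof}

\begin{lemma}\label{largec}
Regard $\CF_\Gamma$ as a function of $c$ and of $\delta_e=\Delta_e-c/24$. As $c\to\infty$,
\[
\log\CF_\Gamma=f_0+c^{-1}f(\delta)+O(c^{-2}),
\]
locally uniformly in $\delta$. Here $f_0\in\BQ[[Q]]$, and the coefficients of $f$ are polynomials in the $\delta_e$ over $\BQ$.
\end{lemma}
\begin{proof}
The Ward identity gives
\[
\sum_n\rho(L_nv_1,v_2,v_3)\,\xi^{-n-2}=T(z)\Bigl(\frac{dz}{d\xi}\Bigr)^2+\frac c{12}\{z,\xi\},
\]
where $\{\,,\}$ is the Schwarzian derivative and
\[
T(z)=\frac{\Delta_1}{z^2}+\frac{\Delta_2}{(1-z)^2}+\frac{\Delta_1+\Delta_2-\Delta_3}{z(1-z)} .
\]
If all $\Delta_i$ equal $c/24$, then $T(z)=\frac c{12}\{\tau,z\}$, by the classical differential equation of the modular function. The right side of the Ward identity then equals $\frac c{12}\{\tau,\xi\}=c/(24\xi^2)$. So all one-point values $\rho(L_{-n}v_1,v_2,v_3)$ with $n>0$ vanish.

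Apply Lemma \ref{exp} with $\kappa=1/c$. At $\kappa\Delta_e=1/24$ we have $N_n=n^3/12\neq0$. Hence $\kappa\log\CF_\Gamma=\Phi(\kappa,\kappa\delta)$, where $\Phi$ is regular at the origin and $\Phi(0,\cdot)$ vanishes there to second order. Taylor expansion of $\Phi$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Lemma \ref{exp} with $\kappa=\ep_1$. At $\ep_1=0$ we have $N_n=n(n^2\ep_2^2-4a_e^2)/2\ep_2\neq0$, so $\CF_\Gamma$ satisfies (P2). Together with Lemma \ref{poles}, this shows that $\CF_\Gamma$ is recursive.

As $\ep_1\to\infty$, we have $c=6\ep_1/\ep_2+O(1)$ and $\delta_e=-\frac1{24}-a_e^2/\ep_1\ep_2$. Lemma \ref{largec} gives
\[
\log\CF_\Gamma=f_0+f_1\,\ep_2/\ep_1+O(\ep_1^{-2}),\qquad f_1=\tfrac16f(-\tfrac1{24},\dots,-\tfrac1{24}).
\]
The factor $\exp(f_0+f_1\ep_2/\ep_1)$ does not depend on $a$, so multiplying by it preserves (P1) and (P2). The theorem now follows from Proposition \ref{geomrec} and Lemma \ref{rigid}. \qed

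\begin{corollary}\label{scheme}
Let $Z'$ be a recursive series whose coefficients are homogeneous of degree zero and even in each internal $a_e$. Assume that $\ep_1\ep_2\log Z'$ has poles only on the hyperplanes $H_\nu=0$. Then
\[
Z'(Q)=\exp\Bigl(\frac{\Pi-\sum_eu_ea_e^2}{\ep_1\ep_2}\Bigr)\,Z_\Gamma(\re^{u_e}Q_e),
\]
where $e$ runs over the internal edges and $u_e\in\BQ[[Q]]$ has no constant term. The coefficients of the series $\Pi$ are quadratic forms in $\ep_1,\ep_2$ and the external parameters.
\end{corollary}
\begin{proof}
The block $\CF_\Gamma$ is symmetric in $\ep_1,\ep_2$, so it satisfies the hypotheses. By Theorem \ref{main}, so does $Z_\Gamma$. So does the right side for any $u_e$ and $\Pi$, because $a_e'^2=a_e^2-rs\ep_1\ep_2$ on $H_\nu=0$.

In the first degree where the two sides differ, the difference has no pole on any $H_\nu=0$. It is therefore a quadratic form divided by $\ep_1\ep_2$. By evenness it can be absorbed into $u_e$ and $\Pi$. Continue by induction on the degree.
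\end{proof}

The hypotheses hold for conformal blocks in any local coordinates tangent to $\xi$, by the proofs of Lemmas \ref{poles} and \ref{exp}. So by \cite{AFLT} they hold for Nekrasov's partition functions of linear quivers, up to the signs of the $Q_e$. In this sense $Z_\Gamma$ extends Nekrasov's definition.

\section{\texorpdfstring{$Z^\pb_\Gamma$}{Zpar} and conformal blocks of \texorpdfstring{$\slhat$}{affine sl2}}\label{aff}
In this section the labels $\nu$ and the quantities $P_\nu,D_\nu,R_\nu$ are those of the parabolic case.

Realize $\fsl_2$ by the vector fields $\sE=t^2\partial_t$, $\sH=2t\partial_t$, $\sF=-\partial_t$ on an auxiliary projective line. As Chevalley generators of $\slhat=\fsl_2((\xi))\oplus\BC K$ take
\[
\sE_1=\sE,\qquad\sF_1=\sF,\qquad\sE_0=-\sF\xi,\qquad\sF_0=-\sE\xi^{-1}.
\]
Let $M(a)$ now be the Verma module whose highest weight, shifted by the Weyl vector, is given by
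\[
\mu(\sH_1)=\frac{2a-\ep_2}{\ep_1},\qquad\mu(\sH_0)=\frac{-2a-\ep_2}{\ep_1}.
\]
Its spin $j$ satisfies $2j+1=\mu(\sH_1)$, and its level satisfies $K+2=-2\ep_2/\ep_1$. We use the contravariant form for which $\sF_i$ is adjoint to $-\sE_i$.

Place such a module at $z=0$. Transport it to $1$ and $\infty$ by letting $\gamma$ act on both $z$ and $t$. The three Borel subalgebras of $\fsl_2$ are distinct. So there is a unique functional $\rho$ with $\rho(v_1,v_2,v_3)=1$ that is invariant under the $\fsl_2$-valued functions with poles only at the marked points. Define $\CF_\Gamma^\pb$ by contraction as before, with weight $Q_{e,0}^{d_0}Q_{e,1}^{d_1}$ in degree $d_0\alpha_0+d_1\alpha_1$.

\begin{theorem}\label{main_par}
For every $\Gamma$ there are series $g$, $g'$ and $g_e$ in $\BQ[[Q]]$, without constant term, such that
\[
\CF^\pb_\Gamma(Q)=\exp\Bigl(g+\frac{g'\ep_2+\sum_eg_ea_e}{\ep_1}\Bigr)\,Z^\pb_\Gamma(\widetilde Q).
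\]
Here the sum is over all edges, and on the internal edges $\widetilde Q_{e,0}=\re^{g_e}Q_{e,0}$ and $\widetilde Q_{e,1}=\re^{-g_e}Q_{e,1}$.
\end{theorem}

The moduli $Q_{e,0}Q_{e,1}$ of the curve are not affected by this change of variables.

\subsection{Singular vectors}
The Kac--Kazhdan determinant \cite{KK} in degree $\eta$ is, up to a constant,
\begin{equation}\label{KK}
\prod_{\beta,\,r}\bigl(\mu(\beta^\vee)-r\bigr)^{\dim M_{\eta-r\beta}}\ \prod_{n,r\geq1}(K+2)^{\dim M_{\eta-rn(\alpha_0+\alpha_1)}},
\end{equation}
where $\beta$ runs over the positive real roots and $r\geq1$. These roots are $\beta=\frac{s\mp1}2\alpha_0+\frac{s\pm1}2\alpha_1$ with $s$ odd, and $\mu(\beta^\vee)-r=-H_\nu/\ep_1$. On $H_\nu=0$ there is a singular vector $\chi_\nu$ of degree $r\beta$, generically unique up to a scalar. Its degree is recorded by $Q^\nu$, and it generates a copy of $M(a')$.

The following lemma is close to the formulas of \cite{MFF,AY}. We include a proof because we need the exact constants.

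\begin{lemma}\label{sing}
Normalize $\chi_\nu$ so that its coefficients, as a noncommutative polynomial in $\sF_0,\sF_1$, have sum $1$. Then \eqref{fusion} and \eqref{norm} hold with $\varkappa=\ep_1$.
\end{lemma}
\begin{proof}
Put $u_1=(a_3-a_2)/\ep_1=j_3-j_2$ and $u_0=(a_3+a_2)/\ep_1=j_2+j_3-K/2$. Invariance under $\sF+\sH/2$ and under $\sE/z-\sH/2$ gives
\begin{align*}
\rho(\sF_1^{k+1}v_1,v_2,v_3)&=(j_3-j_2-j_1+k)\,\rho(\sF_1^kv_1,v_2,v_3),\\
\rho(\sF_0^{k+1}v_1,v_2,v_3)&=(j_2+j_3-j_1-k)\,\rho(\sF_0^kv_1,v_2,v_3).
\end{align*}
So if $\mu(\sH_i)=p$ is a positive integer, then
\[
\rho(\sF_i^pv_1,v_2,v_3)=\pi_p(u_i),\qquad\pi_p(u)=\prod_{k=1}^p\Bigl(u+\frac{p+1}2-k\Bigr).
\]
Moreover, the derivative of the norm of $\sF_i^pv$ with respect to $\mu(\sH_i)$ is $(-1)^p\,p!\,(p-1)!$. This proves the lemma for $s=1$.

Given $\nu$, choose $i$ with $\beta(\sH_i)=-2$. Let $\tilde\nu$ be the label with the same $r$ and with root $s_i\beta$. It has $s+2$ in place of $s$, and the opposite sign. Take $\mu$ on $H_\nu=0$ such that
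\[
p=\mu(\sH_i)=-r-(s+1)\ep_2/\ep_1
\]
is a large positive integer. These points are Zariski dense on the line $\mu(\beta^\vee)=r$. The vector $\sF_i^pv$ generates a Verma submodule $M'$ with shifted weight $s_i\mu$, and $\sF_i$ is locally nilpotent on the quotient. So the singular vector $\sF_i^{p+2r}\chi_\nu$ lies in $M'$. Its coefficients have sum $1$, so it is the vector $\chi_{\tilde\nu}$ of $M'$. In particular, the normalization is possible.

Applying $\rho$, we see that passing from $\nu$ to $\tilde\nu$ multiplies the left side of \eqref{fusion} by
\[
\frac{\pi_{p+2r}(u_i)}{\pi_p(u_i)}=\prod_{k=1}^r\Bigl(u_i+\frac{p-1}2+k\Bigr)\Bigl(u_i-\frac{p-1}2-k\Bigr).
\]
These are the factors of $\ep_1^{-r(s+2)}P_{\tilde\nu}$ coming from the two new rows $l=\pm(s+1)$. This proves \eqref{fusion}.

For the norm, extend $\chi_\nu$ to nearby weights as a vector $\chi$ with $\sE_i\chi=0$. This is possible because $\sE_i$ is surjective in this degree when $p$ is large. Use $\mu(\sH_i)$ and $\mu(\beta^\vee)$ as coordinates. At $\mu(\sH_i)=p$, the vector $\sF_i^{p+2r}\chi$ lies in $M'$ and extends $\chi_{\tilde\nu}$.

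We compute the derivative of its norm with respect to $\mu(\sH_i)$ in two ways. By the $\fsl_2$ relations, it is $(-1)^p(p+2r)!\,(p+2r-1)!\,\langle\chi,\chi\rangle$. Since $M'$ lies in the radical, it is also $(-1)^p\,p!\,(p-1)!$ times the norm of that vector in $M'$. So passing from $\nu$ to $\tilde\nu$ multiplies the leading term of the norm by
\[
\prod_{k=1}^{2r}(p+k)(p+k-1)=\ep_1^{-4r}\prod_{-r<k\leq r}\ \prod_{l=\pm(s+1)}(k\ep_1+l\ep_2).
\]
This is $\ep_1^{-4r}D_{\tilde\nu}/D_\nu$, which proves \eqref{norm}.
\end{proof}

\subsection{Expansion at the critical level}
As $\ep_1\to\infty$, the weight $\mu$ tends to $0$, which lies at the critical level. The Shapovalov form degenerates there, but the block does not.

\begin{lemma}\label{crit}
There are series $g,g',g_e\in\BQ[[Q]]$ such that
\[
\log\CF^\pb_\Gamma=g+\frac{g'\ep_2+\sum_eg_ea_e}{\ep_1}+O(\ep_1^{-2}).
\]
\end{lemma}
\begin{proof}
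Put $\kappa=K+2$ and $J_e=2j_e+1$, and let $\mathcal R$ be the local ring of $\BQ[\kappa,J_e]$ at the origin. Let $M$ be the Verma module over $\mathcal R$ on an internal edge. Let $L_n$ be the Sugawara operators, with $c=3-6/\kappa$. The operators $\kappa L_n$ preserve $M$, and modulo $\kappa$ they commute with $\slhat$. For $n>0$ they kill $v$, so they vanish modulo $\kappa$. Hence $L_n$ itself preserves $M$ for $n>0$.

A Virasoro primary vector of degree $d_0\alpha_0+d_1\alpha_1$ has weight $\Delta=(J^2-1)/4\kappa+d_0$. For this weight, $N_n=-n^3/2$ at the origin. So the operator $\Sigma$ of \eqref{Sigma} is invertible over $\mathcal R$.

We claim that in each degree the primary vectors form a direct summand of $M$, on which the form is unimodular. Assume this in lower degrees. Consider the descendants $u(\kappa\partial_\bx)\exp(\sum x_nL_{-n})\pi\,|_{\bx=0}$ of a basis of lower primaries $\pi$, where $u$ runs over monomials. Consider also the coefficients of the functionals $\langle\pi,\exp(\sum y_nL_n)\,\cdot\,\rangle$. Both are defined over $\mathcal R$. Their pairing matrix is built from $\Sigma$ and the forms on lower primaries, so it is invertible. Hence $M$ splits in this degree into the span of the descendants and the common kernel of the functionals. That kernel is the space of primary vectors.

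The splitting is orthogonal. The Gram determinant of the descendants is a unit times $\kappa^m$, where $m$ is the total number of factors in all the monomials $u$. The partitions of $N$ have $\sum_{n,r\geq1}p(N-nr)$ parts in total. So $m$ is exactly the exponent of $K+2$ in \eqref{KK}. The other factors of \eqref{KK} are units of $\mathcal R$. Thus the form on the primary vectors is unimodular, as claimed.

The functional $\rho$ is also a conformal block for the Sugawara Virasoro algebra \cite[Ch.~9]{FB}. Decomposing along the primary vectors, we obtain
\[
\CF^\pb_\Gamma=\sum_\bd C_\bd\,Q^\bd\;\CF_\Gamma\bigl(c,\ (J_e^2-1)/4\kappa+d_{e,0};\ Q_{e,0}Q_{e,1}\bigr),
\]
where $d_{e,0}=0$ on external edges. The coefficient $C_\bd$ is the contraction of the values of $\rho$ on primary vectors with the inverse forms on them. By the claim, $C_\bd\in\mathcal R$.

Now $\kappa$ and the $J_e$ are linear forms in $\ep_2$ and $a$, divided by $\ep_1$. So $C_\bd$ is a constant, plus such a linear form divided by $\ep_1$, plus $O(\ep_1^{-2})$. The Virasoro blocks in the sum have
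\[
c=\frac{3\ep_1}{\ep_2}+3,\qquad\delta_e=d_{e,0}-\frac18+O(\ep_1^{-1}).
\]
By Lemma \ref{largec} they have expansions of the same kind. Hence so do $\CF^\pb_\Gamma$ and its logarithm.
\end{proof}

\subsection{Proof of Theorem \ref{main_par}}
By \eqref{KK} and Lemma \ref{sing}, the proof of Lemma \ref{poles} shows that $\CF_\Gamma^\pb$ satisfies (P1). The factor $K+2$ gives no pole at finite nonzero $\ep_1$. Next apply Lemma \ref{exp} with $\kappa=\ep_1$. At $\ep_1=0$ the $N_i$ are nonzero multiples of $s\ep_2\mp2a_e$ and of $\ep_2$, so (P2) holds too.

Take $g,g',g_e$ from Lemma \ref{crit}. On $H_\nu=0$ we have $a'_e=a_e\mp r\ep_1$, and also $\widetilde Q^\nu=\re^{\mp rg_e}Q^\nu$. Therefore
\[
\re^{g_ea_e/\ep_1}\,\widetilde Q^\nu=\re^{g_ea'_e/\ep_1}\,Q^\nu\qquad\text{on }H_\nu=0 .
\]
With Proposition \ref{geomrec}, this shows that the right side of the theorem satisfies (P1). It also satisfies (P2). The two sides agree up to $O(\ep_1^{-2})$, so they are equal by Lemma \ref{rigid}. \qed

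\end{document}
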